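\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newtheorem{cor}{Corollary}[section]
\newtheorem{theorem}[cor]{Theorem}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lemma}[cor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[cor]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\st}{{\mathfrak s}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\tilde\Sigma}
\newcommand{\Pt}{\tilde P}
\newcommand{\dr}{\partial}
\newcommand{\ep}{\varepsilon}

\title{Every closed orientable 3-manifold is an AdS manifold with particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
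A closed anti-de Sitter 3-manifold is Seifert fibered. We prove that no topological restriction remains once massive particles are allowed: every closed oriented 3-manifold has an AdS metric with cone singularities of angle less than $2\pi$ along disjoint closed time-like geodesics. The metric can be found in any homotopy class, with all angles arbitrarily close to $2\pi$. It follows that every such manifold also carries a smooth solution of the Einstein--dust equations with negative cosmological constant. The proof uses particles with closed world-lines to perform earthquakes on a hyperbolic surface with a cone singularity.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection*{Closed AdS manifolds.}

An anti-de Sitter (AdS) manifold is a Lorentz manifold of constant curvature $-1$. In this paper it is always 3-dimensional, oriented and time-oriented. Two classes of such manifolds are well understood, and in both the topology comes from a surface.

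The globally hyperbolic ones with closed Cauchy surface are products. In genus at least $2$, Mess \cite{mess} classified the maximal ones by a left and a right hyperbolic metric. The closed ones are complete by a theorem of Klingler \cite{klingler}, which extends work of Carri\`ere \cite{carriere}, and are therefore Seifert fibered by Kulkarni and Raymond \cite{KR}. They are described by a hyperbolic surface together with an equivariant contracting map to the hyperbolic plane \cite{salein,kassel,GK,tholozan}.

\subsection*{Particles.}

A {\it particle} is a cone singularity of angle $\theta\in(0,2\pi)$ along a time-like geodesic. It represents a point of positive mass $2\pi-\theta$, without spin. An {\it AdS manifold with particles} is a manifold with an AdS metric outside a locally finite family of disjoint particles. In particular, no collision is allowed.

Bonsante and Schlenker \cite{BS} showed that the classification of Mess, and the Earthquake Theorem with it, survive the introduction of particles of angle less than $\pi$. Larger angles were studied in \cite{BBS1,BBS2}. For closed manifolds, Janigro \cite{janigro} extended the construction by contracting maps to surfaces with cone points, allowing also spin, and Diaf, Mesbah and Sagman \cite{DMS} obtained large families of branched examples. In these constructions the manifold is again fibered by time-like geodesics. As far as we know, no closed AdS manifold with particles was known which is not Seifert fibered. (Singularities along space-like lines are a different matter, see \cite{danciger}.)

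\subsection*{Which manifolds carry AdS metrics with particles?}

Our main result is that all of them do, even when the individual masses are required to be small.

\begin{theorem}\label{tm:main}
Let $M$ be a closed oriented 3-manifold and let $\kappa>0$. Every homotopy class of time-oriented Lorentz metrics on $M$ contains an AdS metric with particles whose cone angles all lie in $(2\pi-\kappa,2\pi)$.
\end{theorem}

The homotopy class of a singular metric is that of its future-pointing vector fields, see section 2. The theorem applies for instance to hyperbolic manifolds and to connected sums. It is a Lorentz counterpart of Souto's theorem \cite{souto} that every closed orientable 3-manifold is a hyperbolic cone-manifold with angle close to $2\pi$. The proofs are unrelated.

\subsection*{Dust.}

Each particle can be replaced by a thin tube of pressureless matter, with no change outside the tube. This gives a statement in which no singularity appears.

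\begin{theorem}\label{tm:dust}
On a closed oriented 3-manifold, every homotopy class of time-oriented Lorentz metrics contains a smooth solution of the Einstein--dust equations
\begin{equation}\label{eq:dust}
\operatorname{Ric}-\tfrac12\operatorname{Scal}\,g-g=\mu\,u^\flat\otimes u^\flat~,\qquad g(u,u)=-1~,\qquad \mu\geq0~.
\end{equation}
The metric is AdS outside a finite union of disjoint solid tori.
\end{theorem}

\subsection*{Braids of particles.}

Both results come from the fact that the particles can be knotted in an arbitrary way.

\begin{theorem}\label{tm:link}
For every link in $S^3$ there is an AdS metric with particles on $S^3$ in which each component of the link is a particle of angle less than $\pi$.
\end{theorem}

The metric has other particles as well, with angles close to $2\pi$. They are the ones which drive the construction.

\subsection*{Outline of the proofs}

Consider an AdS manifold fibered by time-like lines over a hyperbolic surface with a cone point. The surface does not evolve along the fibers. If however the manifold contains a closed time-like geodesic, we can give this geodesic a small mass, and the hyperbolic metrics below and above it then differ by a small earthquake. The proof turns this observation into a way to move particles around each other.

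\begin{enumerate}
\item In section 4 we find such closed geodesics. The surface has one cone point $p$, of angle slightly larger than $2\pi/3$, and very short boundary components. The geodesics are perturbations of a closed light-like geodesic lying over a horocycle.
\item In section 5 we compute the earthquake. A long succession of them, with well chosen parameters, is exactly one {\it clockwise} turn of $p$ around a boundary component.
\item In section 6 we close up the resulting mapping tori by solid tori. Positivity of the masses makes this add {\it counterclockwise} full twists. The two signs being opposite, a covering given by a polynomial produces every closed braid.
\item In section 7 we replace heavy particles by many light ones, or by dust.
\end{enumerate}
Section 8 concludes with a branched covering of $S^3$. The use of coverings is inspired by the theory of universal links \cite{HLM}, and the computation in section 5 is close to Goldman's description of twist flows \cite{goldman}.

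\section{Background material}

\subsection*{The AdS space.}

We use the upper half-plane model of $\HH$, with base point $o=i$. Let $G$ be the universal cover of $PSL(2,\R)$, with the bi-invariant metric defined by $-\det$ on $\mathfrak{sl}(2,\R)$. This is the simply connected AdS space. The quotient $\GG$ of $G\times G$ by the diagonal copy of the center acts on it by $(a,b)\cdot g=agb^{-1}$.

For $x\in\HH$, let $R_x(\phi)=\exp(\phi X_x)\in G$ be the counterclockwise rotation of angle $\phi\in\R$ around $x$. We write $R=R_o$; in $SL(2,\R)$,
$$R(\phi)=\begin{pmatrix}\cos(\phi/2)&\sin(\phi/2)\\-\sin(\phi/2)&\cos(\phi/2)\end{pmatrix}~.$$
The center of $G$ is generated by $R(2\pi)$. The time-like geodesics are the sets
$$\cL(x,y)=\{g\in G~|~gy=x\}~,$$
and $t\mapsto gR_y(t)=R_x(t)g$ is future-directed. We orient $G$ by the orientation of $\HH$, through $g\mapsto go$, followed by the future direction. Then $(R_x(\phi),R_y(\phi))$ is the right-handed rotation of angle $\phi$ around $\cL(x,y)$.

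\subsection*{Stationary metrics.}

Let $(S,h)$ be an oriented Riemannian surface of curvature $K$, and let $\varpi$ be a primitive of its area form. On $S\times\R$ consider
\begin{equation}\label{eq:stat}
g=\tfrac14\left(h-(dt+\varpi)^2\right)~.
\end{equation}
Planes orthogonal to $\dr_t$ have curvature $4K+3$, and planes containing $\dr_t$ have curvature $-1$. So \eqref{eq:dust} holds with $u=2\dr_t$ and $\mu=4(K+1)$. Such solutions are classical in $2+1$ gravity, see e.g.\ \cite{clement,LRS}.

For $S=\HH$ we recover $G$, seen as the unit tangent bundle of $\HH$ with its Levi-Civita connection. The projection is $g\mapsto gy$, and translation in $t$ is right multiplication by $R_y(t)$. If $h$ is hyperbolic with a cone point, and $\varpi=(\cosh s-1)d\phi$ in polar coordinates around it, then the fiber over that point is a cone singularity of the same angle. We then say that $\varpi$ is {\it standard} at that point.

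\subsection*{Particles.}

The universal cover of $G\setminus\cL(x,y)$ has coordinates $s>0$, $\phi,t\in\R$ in which the metric is
\begin{equation}\label{eq:cyl}
\tfrac14\left(ds^2+\sinh^2\!s\,d\phi^2-(dt+\cosh s\,d\phi)^2\right)
=\tfrac14\left(ds^2-d\phi^2-dt^2-2\cosh s\,d\phi\,dt\right)~.
\end{equation}
The pair $(\phi_l,\phi_r)\in\R^2$, corresponding to $(R_x(\phi_l),R_y(\phi_r))$, acts by $(\phi,t)\mapsto(\phi+\phi_l,t-\phi_r)$. A punctured neighborhood of a closed particle of angle $\theta$ is the quotient of $\{s<s_0\}$ by a lattice $\Lambda\subset\R^2$, in which the meridian is $(\theta,\theta)$. The particle is {\it rational} if $\phi_l(\Lambda)$ is discrete. This property passes to finite covers, branched or not.

A {\it future field} is a continuous vector field which is time-like and future-pointing outside the particles, and non-zero, tangent and future-pointing along them. Future fields form a non-empty convex set, so they define a homotopy class of non-vanishing vector fields. For smooth metrics this class determines the homotopy class of the time-oriented metric. For singular metrics we take it as the definition.

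\subsection*{Deformations.}

We need the following relative form of the Ehresmann--Thurston principle, see \cite{CEG}.

\begin{lemma}\label{lm:ET}
Let $N$ be an AdS manifold with developing map $D$ and holonomy $H$. Let $V'\subset V$ be open subsets, with $\overline{V'}\subset V$ and $N\setminus V'$ compact. Let $H_n\to H$ be representations, and let $D_n$ be $H_n$-equivariant local diffeomorphisms, defined on the preimage of $V$ in $\tilde N$ and converging smoothly to $D$ on compact sets. For large $n$, the restriction of $D_n$ over $V'$ extends to an $H_n$-equivariant local diffeomorphism $\tilde N\to G$, and these extensions converge to $D$.
\end{lemma}

\begin{proof}
Equivariant maps are sections of flat bundles with fiber $G$. Over a compact neighborhood of $N\setminus V'$ these bundles can be identified so that the flat connections converge. Interpolate between the sections $D_n$ and $D$ with a cut-off function supported in $V$. Transversality to the connection is an open condition.
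\end{proof}

\section{Fibered AdS manifolds over a singular surface}

\subsection*{States.}

From now on $\Sigma$ is a closed disk in the plane with two open disks removed, and with a marked interior point $p$. The outer boundary is $b_0$ and the inner ones are $b_1,b_2$. For $i=1,2$, we let $\delta_i$ be the curve surrounding $b_i$ and $p$, obtained from two arcs joining $p$ to $b_1$ and to $b_2$ and meeting only at $p$. All these curves are oriented counterclockwise. The letter $p$ also denotes a small counterclockwise loop around $p$.

We write $b=b_1$ and $\delta=\delta_1$, and let $P$ be the part of $\Sigma$ enclosed by $\delta$. The group $\pi_P=\pi_1(P\setminus p)$ is free on $b$ and $p$, with $\delta=bp$. Finally $Z=\dr\Sigma\cup\{p\}$, and $\St$ is the universal cover of $\Sigma\setminus p$.

\begin{defi}
A {\it state} $\st$ consists of:
\begin{itemize}
\item a hyperbolic metric $h$ on $\Sigma$ with geodesic boundary and a cone point of angle $\theta$ at $p$, with developing map $\dev$;
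\item a representation $(j,\rho):\pi_1(\Sigma\setminus p)\to\GG$, where $j$ projects to the holonomy of $h$, which sends $p$ to a pair of rotations of angle $\theta$;
\item a $\rho$-equivariant smooth map $f:\St\to\HH$ with $\|df\|_h<1$, locally constant over a neighborhood of $Z$.
\end{itemize}
States are considered up to the action of $\GG$.
\end{defi}

Following \cite{GK,janigro}, set
$$E(\st)=\{(z,g)\in\St\times G~|~gf(z)=\dev(z)\}/\pi_1(\Sigma\setminus p)~.$$
The map $(z,g)\mapsto g$ is a local diffeomorphism, since a vector $\dot z$ in its kernel would satisfy $g_*df(\dot z)=d\dev(\dot z)$. So $E(\st)$ is an AdS manifold with holonomy $(j,\rho)$. It is completed by a particle of angle $\theta$ over $p$. The flow $g\mapsto gR_{f(z)}(t)$ makes it a principal $\R$-bundle over $\Sigma$ with time-like fibers, and the time $2\pi$ map of this flow is an isometry.

\subsection*{Earthquakes.}

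In all the states that we use, $\rho$ sends $b_0,b_1,b_2,\delta$ to non-trivial rotations of $\HH$. For $\gamma\in\{b,p,\delta\}$ choose an annulus foliated by curves equidistant from $\gamma$: a collar of the geodesic $\delta$, and thin annuli close to $b$ and $p$ but disjoint from them. Suppose that $f$ is locally constant over these three annuli.

To each lift of an annulus we attach two elements of $\mathfrak{sl}(2,\R)$. The element $X_\gamma$ generates the unit speed translation along the oriented axis of $j(\gamma)$ if $\gamma=b,\delta$, and the unit speed rotation around its fixed point if $\gamma=p$. The element $Y_\gamma$ generates the unit speed rotation around the fixed point of $\rho(\gamma)$, which is the value of $f$ on that lift.

The {\it twist} along $\gamma$ by $(t_\gamma,u_\gamma)$ moves $(\dev,f)$ on the left of each lift by $(\exp t_\gamma X_\gamma,\exp u_\gamma Y_\gamma)$, relative to the right side. On the lift itself, $\dev$ is replaced by $\exp(\chi t_\gamma X_\gamma)\dev$, where $\chi$ is a fixed function of the distance to $\gamma$ going from $0$ to $1$. The holonomy is modified accordingly. The result is a new state, which agrees with the old one near $Z$ and on $\pi_P$. Twists commute and are additive in the parameters. Moreover:
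\begin{itemize}
\item $u_b$ and $u_p$ have no effect on the state, and $u_\delta$ only matters modulo $2\pi$;
\item the twist along $b$ or $p$ is the pull-back by a diffeomorphism which rotates a neighborhood of $b$ or $p$ by $t_b$ or $t_p$;
\item let $L$ be the length of $\delta$. If $t_\delta=-L$ and $\exp(u_\delta Y_\delta)=\rho(\delta)^{-1}$ in $PSL(2,\R)$, then the twist along $\delta$ is the pull-back by the Dehn twist which gives $P$ one full clockwise turn.
\end{itemize}

\subsection*{Transitions.}

\begin{defi}
Let $\st,\st'$ be states which agree near $Z$. A {\it transition} from $\st$ to $\st'$ is an AdS metric with particles on $\Sigma\times\R$ such that:
\begin{enumerate}
\item it is the metric of $E(\st)$ for $t\ll0$ and that of $E(\st')$ for $t\gg0$, in some trivializations of these bundles;
\item near each component of $Z\times\R$, a developing map sends each line $\{z\}\times\R$ diffeomorphically onto $\cL(\dev(z),f(z))$;
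\item the particles are $\{p\}\times\R$ and finitely many closed curves;
\item there is a future field which is homotopic to $\dr_t$, by a homotopy supported in a compact subset of $(\Sigma\setminus Z)\times\R$.
\end{enumerate}
\end{defi}

Transitions can be pulled back by diffeomorphisms of $\Sigma$. They can also be composed. Indeed, after translating a transition from $\st'$ to $\st''$ by a large multiple of $2\pi$, we can glue it to a transition from $\st$ to $\st'$ along a slab of $E(\st')$.

\subsection*{Caps.}

The boundary components will be closed by the following lemma.

\begin{lemma}\label{lm:cap}
Let $S\subset\HH$ be a strip along the right side of an oriented geodesic with unit generator $X$. Suppose that a neighborhood of a boundary torus of an AdS manifold is the quotient of $\{g\in G~|~gy\in S\}$ by the group generated by
$$m=(\exp(lX),R_y(-A))~,\qquad m'=(\exp(l'X),R_y(A'))~,$$
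where $0<l<A$ and $l'/l\in\Q$. Let $\theta_0\in(0,2\pi]$ and $\kappa>0$. Then the metric extends, with particles, to the Dehn filling with meridian $m$. The core is a rational particle of angle $\theta_0$, or is regular if $\theta_0=2\pi$. The other new particles have angles in $(2\pi-\kappa,2\pi)$. The solid torus is Seifert fibered by time-like geodesics transverse to its meridian disks, and the core and the new particles are fibers.
\end{lemma}

\begin{proof}
Let $n$ be a large multiple of the denominator of $l'/l$. Take a hyperbolic quadrilateral with a base of length $l/n$ and two sides of length $r$ orthogonal to the base. On the fourth side attach an isosceles triangle with apex angle $\theta_0/n$. Glue $n$ copies of this pentagon around the apex. We obtain a disk $B$ with geodesic boundary of length $l$, a central point of angle $\theta_0$, and $n$ other cone points. Their angles are sums of four acute angles, so they are less than $2\pi$.

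The area of a hyperbolic triangle is less than the length of each side. Hence the area of $B$ has limit at most $l$ as $r\to0$. It tends to $2\pi n-\theta_0$ as $r\to\infty$. Choose $r$ so that the area is $A$. By Gauss--Bonnet, each of the $n$ cone points then has angle $2\pi-(A+\theta_0)/n$.

Endow $B\times\R$ with the metric \eqref{eq:stat}, with $\varpi$ invariant under $\Z/n$ and standard at the cone points. Since $\int_{\dr B}\varpi=A$, the holonomy of $\dr B\times\{0\}$ is $m$. The isometry $m'$ of the boundary extends to $B\times\R$ as a lift of the rotation of $B$ by $l'/l$ turns. Its $n$-th power is a translation of the fibers, which is non-trivial because $m$ and $m'$ generate a group of rank two. The quotient of $B\times\R$ by $m'$ is the required solid torus.
\end{proof}

\section{A closed time-like geodesic}

\subsection*{A family of orbifolds.}

We first study a limit case in which the boundary components are cusps and $\theta=2\pi/3$. Let $O(L,\tau)$ be the orbifold obtained by gluing, with twist $\tau$, two surfaces along a geodesic $\delta$ of length $L$. The first is $P$, with one cusp and one point of order $3$. The second is a pair of pants $P'$ with two cusps. We assume that
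$$0<L\leq L_0~,\qquad\mbox{where }\cosh(L_0/2)=1+\sqrt3~.$$
Let $\Gamma$ be the Fuchsian group of $O(L,\tau)$, normalized so that $p=R(2\pi/3)$ and $b(z)=z+w$. Since $\tr(bp)=-2\cosh(L/2)$,
$$w=\frac2{\sqrt3}\,(1+2\cosh(L/2))>2\sqrt3~.$$
For $\gamma\in PSL(2,\R)$ let $|\gamma|$ be the absolute value of its lower left entry. Thus $|p^{\pm1}|=\sqrt3/2$.

\begin{lemma}\label{lm:gap}
If $\gamma\in\Gamma$ belongs neither to $\langle b\rangle$ nor to $\langle b\rangle p^{\pm1}\langle b\rangle$, then $|\gamma|>\sqrt3/2$.
\end{lemma}

\begin{proof}
First let $\gamma\in\Gamma_P=\langle b,p\rangle$. The isometric circles of $p^{\pm1}$ have radius $2/\sqrt3$ and centers $\pm1/\sqrt3$, so they lie over $[-\sqrt3,\sqrt3]$. Suppose that $\gamma'\infty\in[-\sqrt3,\sqrt3]$, and let $n\neq0$ and $e=\pm1$. Then $b^n\gamma'\infty$ is outside this interval. Hence $p^eb^n\gamma'\infty$ is inside it, and
$$|p^eb^n\gamma'|=|p^e|\cdot|b^n\gamma'\infty-p^{-e}\infty|\cdot|\gamma'|>|\gamma'|~.$$
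The statement for $\Gamma_P$ follows by induction on reduced words.

Let $\Pt\subset\HH$ be the lift of $P$ preserved by $\Gamma_P$. The axis of a conjugate $\delta'$ of $\delta$ has height $\sinh(L/2)/|\delta'|$. So the boundary of $\Pt$ has height at most
$$H=\frac2{\sqrt3}\sinh(L/2)~.$$
Since $\tr(pb^n)=1-n(1+2\cosh(L/2))$, this height is reached only on the $\langle b\rangle$-translates of the axis of $bp$. The points at which it is reached therefore project to a single point of $\delta$.

Now let $\gamma\notin\Gamma_P$. The signed distance between the horoball $\{\operatorname{Im}z\geq1\}$ and its image by $\gamma$ is $2\log|\gamma|$. The geodesic from $\infty$ to $\gamma\infty$ leaves $\Pt$, crosses at least one lift of $P'$, and ends in $\gamma\Pt$. Hence
$$2\log|\gamma|\geq d-2\log H~,$$
where $d$ is the length of the shortest essential arc from $\delta$ to itself in $P'$. This arc is simple, since it appears when a growing collar of $\delta$ first touches itself. By symmetry its endpoints cut $\delta$ into two halves, and $\sinh(d/2)\sinh(L/4)=1$. Thus $e^{d/2}=\coth(L/8)$, and
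$$|\gamma|\geq\frac{\sqrt3}2\,\frac{\coth(L/8)}{\sinh(L/2)}=\frac{\sqrt3}2\cdot\frac1{2C(C-1)}~,\qquad C=\cosh(L/4)~.$$
As $C\leq(1+\sqrt3)/2$, we have $2C(C-1)\leq1$. If $|\gamma|$ were equal to $\sqrt3/2$, the geodesic would cross $P'$ once, along the shortest arc, and both ends of this arc would be the point of $\delta$ found above. But these ends are distinct.
\end{proof}

Let $E(L,\tau)$ be the fibered AdS manifold over $O(L,\tau)$ defined as in section 3 by $f\equiv o$ and
$$\rho(b_1)=\rho(b_2)=1~,\qquad j(p)=\rho(p)=R(2\pi/3)~,$$
with $j(b_1),j(b_2)$ lifted to $G$ along their one-parameter groups. Write $b=\exp V_0$, with $V_0$ nilpotent. Let $a_\lambda\in G$ be the dilation $z\mapsto\lambda z$.

\begin{lemma}\label{lm:null}
There are $\lambda<1$ and $L_1>0$ such that, for all $L\in[L_1,L_0]$ and all $\tau$, the curve $t\mapsto\exp(tV_0)a_\lambda$, $t\in[0,1]$, defines an embedded closed light-like geodesic in the regular part of $E(L,\tau)$. It is homotopic to $bp^3$. For $L=L_1$ it lies over the interior of $P$.
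\end{lemma}

\begin{proof}
Choose $L_1$ so that $H<1/2$ for $L=L_1$. The numbers $2\log|\gamma|$ are the lengths of the arcs from the cusp to itself. They form a discrete set, locally uniformly in $(L,\tau)$, and this set is periodic in $\tau$. So there is $\lambda\in(1/2,1)$ such that the elements considered in Lemma \ref{lm:gap} satisfy $|\gamma|>\sqrt3/(2\lambda)$ for all $L\in[L_1,L_0]$ and all $\tau$.

The curve projects to the horocycle $\operatorname{Im}z=\lambda$, which lies in $\Pt$ if $L=L_1$. A conjugate $p'$ of $p$ has its fixed point at height $\sqrt3/(2|p'|)$. By the formula for $\tr(pb^n)$, the only lifts of the cone point on or above the horocycle are therefore the points $i+nw$. A small circle around $i$ covers the loop $p$ three times, so the horocycle represents $bp^3$. The holonomy of this loop is $(bR(2\pi),R(2\pi))=(b,1)$, and the geodesic closes up.

A self-intersection would give $\gamma\in\Gamma\setminus\langle b\rangle$ and $t,t'$ such that, in $PSL(2,\R)$,
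$$\gamma=\exp(t'V_0)\,a_\lambda\,\rho(\gamma)\,a_\lambda^{-1}\exp(-tV_0)~.$$
Since $\rho(\gamma)$ is a power of $R(2\pi/3)$, this forces $|\gamma|=0$ or $|\gamma|=\sqrt3/(2\lambda)$. Both values are excluded.
\end{proof}

\subsection*{Opening the cone angle.}

We now take
$$3\theta=2\pi+\eta~,\qquad U=2\cos(\theta/2)\in(0,1)~,$$
with $\eta>0$ small. Let $\iota$ be the half-turn of $\Sigma$ around $p$ which exchanges $b_1$ with $b_2$ and $\delta_1$ with $\delta_2$. The quotient $\Sigma/\iota$ is an annulus with one marked point. Its punctured fundamental group is free on $b$ and $q$, where $q^2=p$.

Give $\Sigma/\iota$ the hyperbolic metric with cone angle $\theta/2$ and geodesic boundary of lengths $\ell$ (for $b$) and $\ell'$, and let $h$ be its lift to $\Sigma$. We lift the holonomy by $j(b)=\exp(\ell X_b)$ and $j(q)=R(\theta/2)$. The identity $\tr(bq^2)=\tr(bq)\tr(q)-\tr(b)$ shows that the length $L$ of $\delta$ satisfies
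$$\cosh(L/2)=2\cos(\theta/4)\cosh(\ell'/2)+\cosh(\ell/2)~.$$
So we can use $(\ell,L)$ as parameters. As $\eta,\ell,\ell'\to0$, the metric $h$ converges, on compact subsets of the interior, to one of the orbifolds $O(L_0,\tau)$.

Given $y\in\HH$ and a small $\zeta\geq0$, define
$$\rho(q)=R(\theta/2)~,\qquad\rho(b)=R_y(\zeta)R(-\eta)~.$$
For $\zeta=0$ we take $f\equiv o$. For small $\zeta$ we take an equivariant map $f$, depending smoothly on the parameters and close to that constant map, which is locally constant over a neighborhood of $Z$ and over the three annuli. This defines a state $\st(\ell,L,\zeta)$. By a {\it twisted state} we mean its image under twists with $t_\delta\in[-L,0]$, the other twist parameters being arbitrary.

\begin{prop}\label{pr:geod}
One can choose $\eta>0$ with $\theta<\pi$, a point $y\neq o$, a closed disk $I$ of parameters $(\ell,L)$, a number $\zeta_0>0$ and a knot $c$ in the interior of $(P\setminus p)\times\R$, homotopic to $bp^3$, so that for $(\ell,L)\in I$ and $\zeta\in[0,\zeta_0]$:
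\begin{enumerate}
\item the holonomy of $bp^3$ is $(R_x(\alpha),R_y(\zeta))$ for some $x\in\HH$ and $\alpha\in(\zeta_0,\pi)$;
\item $\rho(b)$ is a rotation of angle $-a$, with $a>\ell$;
\item for every twisted state $\st$, the manifold $E(\st)$ contains an embedded closed time-like geodesic which, oriented towards the future, is isotopic to $c$ in $(\Sigma\setminus Z)\times\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $\zeta=0$, $\ell=\eta/2$ and $\ell'=\eta$. The holonomy of $bp^3$ is $(j(b)R(\eta),1)$. In $SL(2,\R)$ we have $R(\eta)=-p^3=U-(U^2-1)p$. So $j(b)R(\eta)$ has half-trace
$$U\cosh(\ell/2)-(1-U^2)\cosh(L/2)~.$$
Since $1-U$ is of order $\eta$ and $\ell^2$ is of order $\eta^2$, this is less than $1$ for small $\eta$. As $\eta\to0$, the element $j(b)R(\eta)$ tends to $\exp V_0$, and $V_0$ is a future light-like vector. Thus $j(b)R(\eta)=\exp(\alpha X_x)$, with $\alpha>0$ and $\alpha X_x\to V_0$. In particular $\alpha\to0$ and $x\to\infty$.

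The segment $t\mapsto\exp(t\alpha X_x)a_\lambda$, $t\in[0,1]$, is time-like and future-directed, and its ends are identified by the holonomy of $bp^3$. It converges to the segment of Lemma \ref{lm:null}. The manifolds $E(\st)$ converge on compact sets to the corresponding $E(L_0,\tau)$, uniformly in $t_\delta\in[-L,0]$. So for small $\eta$ the segment defines an embedded closed geodesic in each of them. Twists along $b$ and $p$ only change $E(\st)$ by a diffeomorphism. We fix such an $\eta$ and set $y=a_\lambda^{-1}x$, which differs from $o$. The geodesic is a quotient of $\cL(x,y)$.

Now let $(\ell,L)$ vary in a small disk and let $\zeta$ be small. The holonomy of $bp^3$ becomes $(R_x(\alpha),R_y(\zeta))$, with $x$ and $\alpha$ close to their previous values, and it preserves $\cL(x,y)$. The parameter $u_\delta$ lives in a circle and has no effect when $\zeta=0$. So the closed geodesic persists and stays embedded, for all twisted states. Point (2) holds because $a$ is close to $\eta$ and $\ell$ is close to $\eta/2$.

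All these geodesics are connected through embedded curves to those of Lemma \ref{lm:null}, and then to one with $L=L_1$. We take for $c$ this last one.
\end{proof}

The data $\eta,y,I,\zeta_0,c$ are now fixed. We may assume that $c$ lies over the part of $P$ between the three annuli, and that its projection is generic.

\section{The earthquake produced by a particle}

\subsection*{The holonomy.}

Let $\st$ be a twisted state with $\zeta>0$. We look for a representation of the fundamental group of $N=((\Sigma\setminus p)\times\R)\setminus c$ with two properties. It should be the holonomy of $\st$ on the bottom surface $t\ll0$, and it should send the right-handed meridian of $c$ to a rotation of angle $-\ep$.

The lifts of the projection of $c$ cut $\St$ into regions. Given such a representation and a region $Q$, let $K(Q)\in\GG$ be the holonomy of the following loop: go up from the base point, travel along the top surface to $Q$, go down, and return along the bottom surface.

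\begin{lemma}\label{lm:hol}
For small $\ep$ there is such a representation, depending smoothly on $\ep$ and $\st$, and equal to the holonomy of $\st$ when $\ep=0$. Up to a common left factor close to $1$, the elements $K(Q)$, for the regions adjacent to $Z$ or to $\delta$, are those by which a twist along $b,p,\delta$ moves $(\dev,f)$. In particular the top surface has the holonomy of the twisted state.

The parameters $t_\gamma$ of this twist depend only on $(\ell,L,\ep)$, and the $u_\gamma$ only on $(\zeta,\ep)$. They are smooth, and
\begin{equation}\label{eq:twist}
\begin{split}
t_b&=\frac{\ep}{\sin(\alpha/2)}\,U\sinh(\ell/2)+O(\ep^2)~,\\
t_p&=\frac{\ep}{\sin(\alpha/2)}\,2\sin(\theta/2)\big(2U\cosh(L/2)+\cosh(\ell/2)\big)+O(\ep^2)~,\\
t_\delta&=-\frac{\ep}{\sin(\alpha/2)}\,(1-U^2)\sinh(L/2)+O(\ep^2)~.
\end{split}
\end{equation}
Moreover $u_\delta=\ep\,u'(\zeta)+O(\ep^2)$, where $|u'(\zeta)|\to\infty$ as $\zeta\to0$.
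\end{lemma}

\begin{proof}
The two factors are treated separately and in the same way. We give the argument for $j$.

{\it Existence.} Use the Wirtinger presentation, seen from below, of the preimage of $c$ in $\St\times\R$. We must assign a point $x_A\in\HH$ to each arc $A$ of the diagram, $j$-equivariantly; the meridian of $A$ is then sent to $R_{x_A}(-\ep)$. The arcs $A_1,\dots,A_n$ met in one period along a lift of $c$ represent all orbits, and the relations read
$$x_{A_{k+1}}=R_{x_{B_k}}(\pm\ep)\,x_{A_k}~,\qquad x_{A_{n+1}}=j(c)\,x_{A_1}~,$$
where $B_k$ is the arc which hides the end of $A_k$. For $\ep=0$ all the $x_{A_k}$ equal the fixed point of $j(c)$. The linearized system is invertible because $j(c)$ is a non-trivial rotation. The implicit function theorem gives a smooth solution, which only involves $j|_{\pi_P}$ and is extended by equivariance.

{\it The top surface.} If $Q$ is on the left of an arc $A$ and $Q'$ is on its right, the loop going up at $Q$ and down at $Q'$ is a right-handed meridian. So
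\begin{equation}\label{eq:cross}
K(Q')=K(Q)\exp(-\ep X_{x_A})~.
\end{equation}
The holonomy $j'$ of the top surface satisfies $K(\gamma Q)=j'(\gamma)K(Q)j(\gamma)^{-1}$. For each $\gamma\in\{b,p,\delta\}$ there is a region $Q_\gamma$, adjacent to the corresponding lift, which is invariant under $\gamma$. Hence $j'(\gamma)$ is conjugate to $j(\gamma)$.

An irreducible representation of $\pi_P$ is locally determined up to conjugacy by these three traces. The representation $j|_{\pi_P}$ is irreducible, and so is $\rho|_{\pi_P}$ because $\zeta>0$ and $y\neq o$. After multiplying $K$ on the left by an element close to $1$, depending smoothly on the data, we therefore have $j'=j$ on $\pi_P$. Then $K(Q_\gamma)$ commutes with $j(\gamma)$, and we can write
$$K(Q_b)=\exp(t_bX_b)~,\qquad K(Q_p)=\exp(t_pX_p)~,\qquad K(Q_\delta)=\exp(-t_\delta X_\delta)~.$$
By equivariance this is the rule defining the twist, on every lift of $P$.

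{\it First order.} The surface $P\setminus p$ retracts onto a rose with petals $b$ and $p$. The arc from $b$ to $\delta$ crosses the first petal, and the arc from $p$ to $\delta$ crosses the second, both from left to right. To first order, the product of the factors \eqref{eq:cross} along a lift of one of these arcs only depends on its algebraic intersection numbers with the lifts of $c$. These can be read in the Cayley tree of $\pi_P$. The edge $[1,b]$ lies on the axis of $bp^3$ and of no other conjugate. The edge $[1,p]$ lies on the axes of $p^3b$, $p^2bp$ and $pbp^2$. Denoting by a prime the derivative at $\ep=0$, and by $X_\gamma$ the unit generator of $j(\gamma)$, we get
\begin{equation}\label{eq:lin}
X_{bp^3}=t_b'X_b+t_\delta'X_{bp}~,\qquad X_{p^3b}+X_{p^2bp}+X_{pbp^2}=t_p'X_p+t_\delta'X_{pb}~.
\end{equation}
In $SL(2,\R)$ one has $\tr(bp^3)=(\tr^2p-1)\tr(bp)-\tr p\,\tr b$. Differentiate this identity with respect to $b$ and to $p$. With an index $0$ for traceless parts, we obtain
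\begin{align*}
(bp^3)_0&=-U\,b_0+(U^2-1)(bp)_0~,\\
(p^3b+p^2bp+pbp^2)_0&=\big(2U\tr(bp)-\tr b\big)\,p_0+(U^2-1)(pb)_0~.
\end{align*}
Here $\tr b=2\cosh(\ell/2)$ and $\tr(bp)=-2\cosh(L/2)$, and the traceless parts of $b$, $p$, $bp$, $bp^3$ are respectively
$$2\sinh(\ell/2)X_b~,\quad2\sin(\theta/2)X_p~,\quad-2\sinh(L/2)X_{bp}~,\quad-2\sin(\alpha/2)X_{bp^3}~.$$
Comparing with \eqref{eq:lin} gives \eqref{eq:twist}.

For $\rho$, the first equation in \eqref{eq:lin} reads $X_y=u_b'Y_b+u_\delta'Y_\delta$. As $\zeta\to0$, both $Y_b$ and $Y_\delta$ tend to $X_o$, which is not proportional to $X_y$. Hence $|u_\delta'|\to\infty$.
\end{proof}

\subsection*{The metric.}

\begin{lemma}\label{lm:step}
Consider a compact set of twisted states with $\zeta>0$. For all small enough $\ep>0$ and every $\st$ in this set, there is a transition from $\st$ to its image $\st'$ under the twist of Lemma \ref{lm:hol}. It has exactly one closed particle, of angle $2\pi-\ep$.
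\end{lemma}

\begin{proof}
By compactness it is enough to treat the terms of large index in a sequence $\st_n\to\st_\infty$, $\ep_n\to0$. Trivialize the bundles $E(\st)$ continuously in $\st$. Let $c_\infty$ be the closed geodesic of $E(\st_\infty)$ given by Proposition \ref{pr:geod}. Use an isotopy from $c$ to $c_\infty$ to transport the representations of Lemma \ref{lm:hol} to the complement of $c_\infty$. They converge to the holonomy of $E(\st_\infty)$. We now prescribe developing maps outside a compact set.

For $t\ll0$ we use the developing map of $E(\st_n)$. For $t\gg0$ we use that of $E(\st_n')$, composed with the element close to $1$ which makes it equivariant.

Near $Z\times\R$, the description of $K$ in Lemma \ref{lm:hol} says that these two maps, compared along a vertical line $\{z\}\times\R$, take their values in the same geodesic $\cL(\dev(z),f(z))$. On a fixed compact interval of times they give two parametrizations of it, both close to the one given by $E(\st_\infty)$. We interpolate between them.

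Near $c_\infty$, let $(r,\phi,\sigma)$ be the radius, the angle and the arc length along the geodesic. The new holonomy of the meridian is the rotation of angle $2\pi-\ep_n$ around a time-like geodesic close to the old axis. The holonomy of the longitude commutes with it, so it is a screw motion along the same geodesic. Hence there is an equivariant map of the form
$$(r,\phi,\sigma)\mapsto k_n\cdot\big(r,\,(1-\ep_n/2\pi)\phi+\mu_n\sigma,\,(1+\nu_n)\sigma\big)~,$$
with $k_n\to1$ in $\GG$ and $\mu_n,\nu_n\to0$. It defines a particle of angle $2\pi-\ep_n$.

All these maps converge to the developing map of $E(\st_\infty)$, so Lemma \ref{lm:ET} extends them for large $n$. Finally, take a future field of $E(\st_\infty)$ equal to $\dr_\sigma$ near $c_\infty$ and to $\dr_t$ outside a slightly larger tube. It is still a future field for large $n$, which gives condition (4).
\end{proof}

The same proof, without the knot, gives a transition between two close enough states with the same metric and holonomy, whose maps $f$ agree near $Z$. Geodesic interpolation between two contracting maps is contracting. Subdividing it, we see that the closeness assumption can be dropped.

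\subsection*{A full turn.}

\begin{prop}\label{pr:turn}
Let $\kappa>0$. There are a state $\st=\st(\ell,L,\zeta)$ and diffeomorphisms $\Phi_1,\Phi_2$ of $\Sigma$ such that, for $i=1,2$:
\begin{enumerate}
\item $\Phi_i$ is the clockwise Dehn twist along $\delta_i$, composed with a diffeomorphism supported near $b_i$ and $p$, which rotates smaller neighborhoods of them by rational numbers of turns;
\item there is a transition from $\st$ to $\Phi_i^*\st$ whose closed particles have angles in $(2\pi-\kappa,2\pi)$.
\end{enumerate}
\end{prop}

\begin{proof}
We compose $n$ transitions given by Lemma \ref{lm:step}, all with the same $\ep$. Twists do not change the holonomy of $\pi_P$, so the total twist is $(nt_\gamma,nu_\gamma)$. We want
$$nt_\delta=-L~,\qquad(nt_b/\ell,\,nt_p/\theta)\in\Q^2~,\qquad\exp(nu_\delta Y_\delta)=\rho(\delta)^{-1}\mbox{ in }PSL(2,\R)~.$$

By \eqref{eq:twist}, $\dr t_\delta/\dr\ep<0$ at $\ep=0$. So for large $n$ the first equation has a solution $\ep=\ep_n(\ell,L)>0$, continuous on $I$, and $n\ep_n$ converges uniformly to a positive function.

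With this choice $(nt_b/\ell,nt_p/\theta)$ converges uniformly on $I$. Up to a positive constant in each coordinate, the limit is
$$(\ell,L)\mapsto\frac L{\sinh(L/2)}\left(\frac{\sinh(\ell/2)}\ell~,~2U\cosh(L/2)+\cosh(\ell/2)\right)~.$$
This map is real analytic on $(0,\infty)^2$. Its Jacobian is not identically zero: for fixed $\ell$ and $L\to\infty$, the Jacobian of the logarithms of the two coordinates is equivalent to $(\frac12\coth(\ell/2)-1/\ell)/L$. So the limit is a diffeomorphism on some closed disk in $I$. By a degree argument, for all large $n$ the image of $(nt_b/\ell,nt_p/\theta)$ contains an open set. We choose $(\ell,L)\in I$ with image in $\Q^2$.

The last condition involves only $\zeta$ and $\ep$. It says that the sum of $nu_\delta$ and of the rotation angle of $\rho(\delta)$ lies in $2\pi\Z$. That angle is a bounded continuous function of $\zeta$, while $u'(\zeta)$ is unbounded and $n\ep_n$ is bounded from below. So there is a compact interval $J\subset(0,\zeta_0]$, independent of $n$, on which the sum varies by more than $2\pi$ for all large $n$. We choose $\zeta\in J$ by the intermediate value theorem.

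All the intermediate states lie in a compact set independent of $n$, and $\ep_n\to0$. So Lemma \ref{lm:step} applies to each of them when $n$ is large. This proves the statement for $i=1$.

The states $\st$ and $\iota^*\st$ have the same metric and holonomy, so there are transitions between them, in both directions, without closed particles. Pulling back the case $i=1$ by $\iota$ then gives the case $i=2$, with $\Phi_2=\iota\Phi_1\iota$.
\end{proof}

\section{Braids of particles}

We write $S^3$ as the union of $D\times S^1$ and of a solid torus $V$ with meridian $\{*\}\times S^1$. The disks $D\times\{t\}$ extend to the pages of an open book, whose binding is the core of $V$. Closed braids lie in $D\times S^1$, and $\Delta^2$ denotes the counterclockwise full twist. A vector field is {\it adapted} to an open book if it is positively transverse to the pages and positively tangent to the binding.

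\begin{prop}\label{pr:braid}
Let $\beta$ be a braid with $d\geq3$ strands, and let $\kappa>0$. There is an AdS metric with particles on $S^3$ such that:
\begin{enumerate}
\item the components of the closure of $\beta$ are rational particles of angle $\theta<\pi$;
\item every other particle is rational or has angle in $(2\pi-\kappa,2\pi)$;
\item some future field is homotopic to an adapted field, by a homotopy which is constant near the closure of $\beta$.
\end{enumerate}
\end{prop}

\subsection*{Three strands.}

Let $D$ be the disk obtained by filling the two holes of $\Sigma$. We still call $b_1,b_2$ the centers of the holes. Let $g_1,g_2$ be the counterclockwise loops around them, based at $p$ and following the arcs of section 3. In the braid group of $(D,\{b_1,b_2,p\})$, the class of $\Phi_i$ pushes $p$ along $g_i^{-1}$.

Let $W$ be any word in $g_1^{-1}$ and $g_2^{-1}$. Composing pull-backs of the transitions of Proposition \ref{pr:turn}, we get a transition from $\st$ to $\Phi^*\st$, where $\Phi$ is the corresponding product of $\Phi_1$ and $\Phi_2$. There is an isometry from $E(\Phi^*\st)$ to $E(\st)$ covering $\Phi$. We use it to glue a slab of the top end to a slab of the bottom end. This gives an AdS metric with particles on the mapping torus of $\Phi$, with the convention $(z,1)\sim(\Phi(z),0)$. The particle over $p$ is rational.

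By condition (2) in the definition of a transition, the boundary tori have the form required in Lemma \ref{lm:cap}. For the inner ones take $m=b_i$. Then $l=\ell<a=A$ by Proposition \ref{pr:geod}, and $l'/l\in\Q$ by Proposition \ref{pr:turn}. We fill them, with a core angle $\theta_0<2\pi/d$. The result is $D\times S^1$, in which $b_1$ and $b_2$ are static particles and $p$ follows $W$.

On the outer torus let $v=\{*\}\times S^1$, oriented towards the future. Since $\Phi$ is the identity near $b_0$, the holonomies of $v$ and $b_0$ have the form
$$(1,R_{y_0}(-T))\qquad\mbox{and}\qquad(\exp(\ell_0X),R_{y_0}(-A_0))~.$$
Here $\ell_0$ is the length of $b_0$, and $X$ generates the translation in the direction of $b_0$. We can add any positive multiple of $2\pi$ to $T$ by gluing further up.

Fix an integer $k\geq1$ and set $m=v-dk\,b_0$. Its left holonomy translates by $l=dk\,\ell_0$ in the direction of $-b_0$, which has $\Sigma$ on its right. Its right holonomy is $R_{y_0}(-A)$, with $A=T-dk\,A_0$. For $T$ large, Lemma \ref{lm:cap} applies with $m'=b_0$. We fill this torus by a solid torus $V$ with regular core.

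\subsection*{A polynomial covering.}

Identify $D$ with a large disk in $\C$, so that $b_2=0$ and $b_1$ are the two critical values of
$$F(z)=z^{d-1}(z-1)~,$$
and so that the two arcs issued from $p$ form the segment $[b_1,b_2]$. When $p$ moves along a loop, its $d$ preimages describe a braid. Let $\xi_1,\xi_2$ be the braids associated to $g_1,g_2$.

\begin{lemma}\label{lm:words}
Every braid with $d$ strands is of the form $W(\xi_1^{-1},\xi_2^{-1})\,\Delta^{2k}$, where $k\geq1$ and $W$ is a word without inverses.
\end{lemma}

\begin{proof}
The preimage of $[b_1,b_2]$ is a star with $d-1$ edges centered at $0$, one of which is prolonged by a further edge beyond the simple critical point. Each edge contains one preimage of $p$. Number first the point on the additional edge, then its neighbor, then the other points in cyclic order around $0$. With the corresponding Artin generators, $\xi_1=\sigma_1$, while $\xi_2$ is the rotation of the last $d-1$ points by one step. So $\xi_2$ is the product of $\sigma_2,\dots,\sigma_{d-1}$ in increasing or in decreasing order.

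One of $\xi_1\xi_2$ and $\xi_2\xi_1$ is therefore the product of all the $\sigma_i$ in monotone order. Conjugating $\sigma_1$ by its powers gives all the $\sigma_i$, so $\xi_1$ and $\xi_2$ generate the braid group. Moreover $(\xi_1\xi_2)^d=\Delta^2$, which is central. Thus $\xi_1$, $\xi_2$ and $1$ are all of the required form, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:braid}]
Write $\beta$ as in Lemma \ref{lm:words}, and construct the closed manifold above with this word $W$ and this integer $k$. Let $D'=F^{-1}(D)$, and consider the branched covering
$$F\times\mathrm{id}:D'\times S^1\to D\times S^1~.$$
Its boundary $b_0'=\dr D'$ covers $b_0$ with degree $d$. The meridian $v-dk\,b_0$ lifts to the closed curve $v-k\,b_0'$. So the covering extends over $V$ without branching.

The pulled back metric is AdS with particles. Those over $p$ have angle $\theta$, and those over $b_1,b_2$ have angle at most $(d-1)\theta_0<2\pi$. All of them are rational. The remaining ones have angle in $(2\pi-\kappa,2\pi)$.

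The particles over $p$ describe the braid $W(\xi_1^{-1},\xi_2^{-1})$ in $D'\times S^1$. Taking $D'$ round, apply the diffeomorphism $(z,t)\mapsto(e^{2\pi ikt}z,t)$. It sends the meridian $v-k\,b_0'$ to $v$, and multiplies the braid by $\Delta^{2k}$. So the manifold is $S^3$, and the particles over $p$ form the closure of $\beta$.

On $D'\times S^1$, condition (4) for transitions and Lemma \ref{lm:cap} show that a future field is homotopic to a field transverse to the disks. The homotopy is constant near the boundary and near the particles over $p,b_1,b_2$. The remaining solid torus is Seifert fibered by time-like geodesics. Its generic fiber is $v$, which is homologous in it to $k\,b_0'$ with $k>0$. Hence the pages extend to annuli transverse to the fibers, and the core is oriented as the boundary of a page. This proves (3).
\end{proof}

\section{Spreading out a particle}

\subsection*{Layers.}

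Let $0<\vartheta<\vartheta_1$. A {\it layer} is a modification of the hyperbolic cone of angle $\vartheta$ near its vertex. The new surface has curvature at least $-1$, and near its center it is the cone of angle $\vartheta_1$. Its {\it defect} $\sigma$ is the area removed minus the area added. By Gauss--Bonnet, the total curvature in excess of $-1$, not counting the center, is
$$m=\vartheta_1-\vartheta-\sigma~.$$
We use two families of layers, depending continuously on $\vartheta,\vartheta_1$ and on a small radius $r$.

{\it Smooth layers.} Take $ds^2+w(s)^2d\psi^2$, $\psi\in\R/\Z$, where $w=\vartheta_1\sinh s$ for $s\leq r$ and $w''=w-\nu$. Here $\nu(s)=(m/r)\chi(s/r)$, where $\chi\geq0$ is a fixed smooth function of integral $1$ supported in $[1,2]$. For $s\geq2r$,
$$w'^2-w^2=\left(\vartheta_1-\int e^{-s}\nu\right)\left(\vartheta_1-\int e^s\nu\right)~.$$
We choose the smallest $m$ for which this equals $\vartheta^2$. Then $w'>w>0$ for $s>0$, and for $s\geq2r$ the surface is the cone of angle $\vartheta$. The derivative of $\sqrt{w'^2-w^2}$ is $-\nu w'/\sqrt{w'^2-w^2}$, which is less than $-\nu$ where $\nu>0$. So $\sigma>0$.

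{\it Polygonal layers.} Take $n$ isosceles triangles with apex angle $\vartheta/n$, forming a regular polygon around the vertex. Replace them by the isosceles triangles with the same bases, with apex angle $\vartheta_1/n$ and legs of length $r$. The new triangles are contained in the old ones. So $\sigma>0$, and we have created $n$ cone points of angle $2\pi-m/n<2\pi$. As $n\to\infty$, $\sigma$ converges, locally uniformly in the parameters, to
$$\vartheta(\cosh r'-1)-\vartheta_1(\cosh r-1)>0~,\qquad\mbox{where }\vartheta\sinh r'=\vartheta_1\sinh r~.$$

In both families the modification takes place within distance $O(r)$ of the vertex, and the inner cone has radius at least $r/2$. The defect tends to $0$ when $r\to0$, and also when $\vartheta_1\to\vartheta$.

\subsection*{Inserting a layer.}

Consider the quotient of \eqref{eq:cyl} by a lattice $\Lambda$ whose meridian has first coordinate $\vartheta$. Set $\psi=\phi/\vartheta$. The metric has the form \eqref{eq:stat} over the cone of angle $\vartheta$, with $\varpi=\vartheta\cosh s\,d\psi$. Replace the cone by a layer, and extend $\varpi$ as a primitive of the area form, with the symmetry of the layer and standard at the $n$ cone points if there are any. By Stokes' formula we can arrange that $\varpi=(\vartheta_1\cosh s-m)\,d\psi$ on the inner cone.

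The action of $\Lambda$ extends if the layer is smooth. It also extends for a polygonal layer if $\phi_l(\Lambda)\subset(\vartheta/n)\Z$. Over the inner cone, the coordinates $\vartheta_1\psi$ and $t-m\psi$ bring the metric back to the form \eqref{eq:cyl}, and $\Lambda$ is replaced by its image under
\begin{equation}\label{eq:layer}
(\phi_l,\phi_r)\mapsto\left(\frac{\vartheta_1}\vartheta\,\phi_l~,~\phi_r+\frac m\vartheta\,\phi_l\right)~.
\end{equation}
We call this a {\it left} layer. The symmetry $(\phi,t)\mapsto(-t,-\phi)$ of \eqref{eq:cyl} exchanges $\phi_l$ and $\phi_r$, and so defines {\it right} layers.

\begin{lemma}\label{lm:spread}
In an arbitrarily thin tube around a closed particle, the metric can be replaced by a smooth solution of \eqref{eq:dust}. If the particle is rational, it can also be replaced by an AdS metric with particles of angles in $(2\pi-\kappa,2\pi)$, for any $\kappa>0$. In both cases the homotopy class is unchanged.
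\end{lemma}

\begin{proof}
The meridian is $(\vartheta,\vartheta)$, with $\vartheta<2\pi$. Insert a left layer with a fixed small radius and with $\vartheta_1$ slightly larger than $\vartheta$. By \eqref{eq:layer} the meridian becomes $(\vartheta_1,\vartheta')$, where $\vartheta'=\vartheta+m=\vartheta_1-\sigma$.

Inside it, insert a right layer from the angle $\vartheta'$ to the angle $2\pi$, with defect $\sigma'$. The meridian becomes
$$\big(\vartheta_1+(2\pi-\vartheta'-\sigma')~,~2\pi\big)=(2\pi+\sigma-\sigma'~,~2\pi)~.$$
As the radius of the second layer varies, $\sigma'$ takes all values in an interval $(0,\sigma_*]$. The number $\sigma_*$ can be chosen independent of $\vartheta_1$ close to $\vartheta$ and, for polygonal layers, of the large integer $n$. Since $\sigma\to0$ as $\vartheta_1\to\vartheta$, we can arrange that $\sigma'=\sigma$. The meridian is then $(2\pi,2\pi)$, and the core is regular. With smooth layers, \eqref{eq:stat} shows that we have a solution of \eqref{eq:dust}.

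With polygonal layers we must check the condition on the lattice. For the first layer it holds for suitable large $n$, because the particle is rational. Let $(\phi_l,\phi_r)$ be a longitude of the original particle, so that $\phi_l\neq\phi_r$. After the first layer, the ratio of the second coordinates of the longitude and of the meridian is
$$\frac{\phi_l}\vartheta+\frac{\phi_r-\phi_l}{\vartheta+m}~.$$
As $\vartheta_1$ decreases to $\vartheta$, $m$ takes all small positive values. So we can choose $\vartheta_1$ making this ratio rational. The condition then holds for the second layer too, again for suitable large $n$. The new particles have masses less than $2\pi/n$.

Finally, the fibers of the two layers are tangent to $\dr_t$ and $\dr_\phi$. Both are positively transverse to the meridian disks, which between the layers are the level sets of $\vartheta'\phi+\vartheta_1t$. So the old and the new metric both have future fields transverse to the meridian disks and equal near the boundary of the tube. Such fields are homotopic relative to the boundary.
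\end{proof}

\section{Proof of the main results}

\subsection*{Proof of Theorem \ref{tm:link}.}

By Alexander's theorem the link is the closure of a braid, which we can take with at least three strands. Apply Proposition \ref{pr:braid}.

\subsection*{Proof of Theorem \ref{tm:main}.}

We use three results from 3-dimensional topology.
\begin{itemize}
\item Every homotopy class of non-vanishing vector fields on $M$ contains the Reeb field of a positive contact form \cite{lutz}.
\item Every positive contact structure is supported by an open book, and then has a Reeb field adapted to it \cite{giroux}. After positive stabilizations, the binding is connected and the pages have positive genus.
\item An open book with connected binding is the pull-back of the open book of $S^3$ with disk pages, under a simple 3-fold covering branched along a closed braid; see \cite{hilden} and \cite[Section 2]{CE}, and compare \cite[Corollaire 5]{giroux}. Simple means that the local degrees are $1$ or $2$.
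\end{itemize}
We thus obtain a simple covering $M\to S^3$, branched along the closure of a braid $\beta$ with at least three strands. The prescribed homotopy class contains a field adapted to the pulled back open book.

Give $S^3$ the metric of Proposition \ref{pr:braid} and pull it back to $M$. The particles over the braid have angle $\theta$ or $2\theta$, both less than $2\pi$, and they are rational. The other particles keep their angles. By point (3) of that proposition, a future field on $M$ is homotopic to an adapted field. Adapted fields form a convex set, so the metric lies in the prescribed homotopy class.

Every particle of angle at most $2\pi-\kappa$ is rational. We apply the second statement of Lemma \ref{lm:spread} to each of them.

\subsection*{Proof of Theorem \ref{tm:dust}.}

Start from a metric given by Theorem \ref{tm:main}, and apply the first statement of Lemma \ref{lm:spread} in disjoint tubes around all the particles. The field $u$ is given by \eqref{eq:stat} on the support of $\mu$. It is extended in any way as a unit future field.

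\section{Some concluding remarks}

\subsection*{Orbifold angles.}

Some freedom in the angles is necessary. If all of them are of the form $2\pi/n$, the manifold is an AdS orbifold. By Selberg's lemma it has a finite cover which is a closed AdS manifold, and this cover is Seifert fibered by \cite{klingler,KR}. The proof shows where this rigidity breaks down. For $\theta=2\pi/3$ the geodesic of section 4 is light-like, and it becomes time-like when the angle is slightly increased.

\subsection*{Angles less than $\pi$.}

The particles in \cite{BS} all have angle less than $\pi$. The closed particles of section 5 are very light, so our construction says nothing about that range. We do not know whether a closed AdS manifold with particles, all of angle less than $\pi$, has to be Seifert fibered.

\subsection*{Other curvatures.}

The negative curvature was used from the start, in the stationary metrics \eqref{eq:stat}. We do not know whether Theorem \ref{tm:main} has an analog for flat or de Sitter metrics with particles.

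\end{document}
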